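# Outlier-Robust Learning of Halfspaces with Dependent Covariates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the learning of a halfspace in $\mathbb R^d$ when the labels are arbitrary and an adversary replaces $o$ of the $n$ examples. For every unknown covariate distribution that is subGaussian and satisfies a small-ball condition, we obtain error $O(\mathrm{opt}+o/n)+\varepsilon$ in time polynomial in $d$ and $1/\varepsilon$. We need no independence, no log-concavity and no density. The result covers randomly perturbed subGaussian distributions and Ising models of width below one. Under the sparse noisy parity assumption, no constant factor is attainable at any width above one. The method combines semidefinite reweighting of the covariates, analyzed by generic chaining, with weighted Huber regression.

## 1 Introduction

The subject of this paper is linear classification from contaminated data. Let $(x_i,y_i)$, $i=1,\dots,n$, be i.i.d. copies of $(x,y)\in\mathbb R^d\times\{\pm1\}$. A halfspace is a function $\mathrm{sgn}(\ell(\cdot))$ with $\ell$ affine. Define
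$$\mathrm{err}(f)=\mathbb P(f(x)\ne y),\qquad \mathrm{opt}=\inf_{f\text{ a halfspace}}\mathrm{err}(f).$$
Nothing is assumed about the law of $y$ given $x$. The learner observes $(X_i,Y_i)$, $i=1,\dots,n$, which are generated as follows.

**Assumption 1.1.** After seeing the whole sample, an adversary chooses a set $\mathcal O$ of $o$ indices and sets $(X_i,Y_i)$ arbitrarily for $i\in\mathcal O$. On the complement $\mathcal I$, we have $(X_i,Y_i)=(x_i,y_i)$.

This is strong contamination, also called nasty noise. We seek, in time polynomial in $d$ and $1/\varepsilon$, a classifier $\hat f$ with
$$\mathrm{err}(\hat f)\le C\Big(\mathrm{opt}+\frac on\Big)+\varepsilon,\tag{1.1}$$
where $C$ depends on neither $d$ nor $\varepsilon$.

Without an assumption on $x$, there is strong evidence that (1.1) is intractable [8]. Positive results therefore concern particular distributions [2, 7, 11, 19, 22], and Daniely [7] asked for approximation algorithms under further ones. Recent work treats log-concave distributions [10, 31] and the uniform distribution on the cube [5, 32]. The standard models of *dependent discrete* covariates, such as Ising models, have remained out of reach. To our knowledge, even at high temperature, no fully polynomial algorithm was known whose error tends to zero with $\mathrm{opt}+\varepsilon$ uniformly in $d$.

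We obtain (1.1) for these models, as a consequence of a theorem on general subGaussian covariates, and we locate the width at which (1.1) becomes hard. The starting point is the method of Sasai and Fujisawa [28] for sparse linear regression, which builds on [3, 25]. They reweight the covariates by a semidefinite min–max problem, bound its value by generic chaining, and then apply weighted Huber regression. We adapt these three steps to the highly non-uniform weights that arise in boosting.

Section 2 summarizes the results and compares them with earlier work. Sections 3 and 4 give the method and the precise statements. Section 5 lists the key propositions, and Section 6 proves them. The appendices complete the proofs of the theorems. Throughout, Assumption 1.1 is in force, $0<\varepsilon,\delta\le1/4$, and $\|\cdot\|$ is the Euclidean or operator norm.

## 2 Our results and relationship to previous studies

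### 2.1 Our results

For a real random variable $Z$, let $\|Z\|_{\psi_2}=\inf\{t>0:\mathbb E e^{Z^2/t^2}\le2\}$.

**Definition 2.1.** A random vector $x$ is *$L$-subGaussian* if $\|\langle x-\mathbb Ex,v\rangle\|_{\psi_2}\le L\|v\|$ for all $v$.

**Assumption 2.1.** For known $L>0$ and $\kappa\in(0,1]$:

1. $x$ is $L$-subGaussian.
2. For every integer $j$ with $1/\kappa\le j\le d$, every $U\in\mathbb R^{j\times d}$ with orthonormal rows, and every $z\in\mathbb R^j$,
$$\mathbb P\big(\|Ux-z\|\le\kappa L\sqrt j\big)\le e^{-\kappa j}.$$

One-dimensional marginals may have large atoms. The learner knows nothing about the distribution beyond $L$ and $\kappa$. The first result is stated precisely as Theorem 3.1.

**Theorem 2.1.** *Under Assumption 2.1 with fixed $\kappa$, the bound (1.1) is attainable with high probability in polynomial time from $\tilde O(d^4/\varepsilon^2)$ examples. The constant $C$ is polynomial in $1/\kappa$, and $\hat f$ is a majority vote of $O(\log(1/\varepsilon))$ halfspaces.*

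An *Ising model* is a distribution on $\{\pm1\}^d$ proportional to $\exp(x^\top Jx/2+\theta^\top x)$, where $J$ is symmetric with zero diagonal. Its *width* is $\max_i\sum_j|J_{ij}|$. We take $\|\theta\|_\infty\le1$, although any constant bound would do.

**Proposition 2.1.** *Assumption 2.1 holds in the following cases, with $L$ and $\kappa$ depending only on the displayed parameters.*

1. *$x=z+e$, where $z$ is any $L_0$-subGaussian vector and, given $z$, the coordinates of $e$ are independent and centered, with variance at least $\sigma^2>0$ and $\psi_2$-norm at most $L_0$.*
2. *$x$ follows an Ising model of width at most $\lambda$, and one of the following holds:*
   - *(a) $\lambda<1$;*
   - *(b) the spectrum of $J$ lies in an interval of length $s<1$;*
   - *(c) $J$ has nonnegative entries, $\theta=0$, and $\|\mathrm{Cov}(x)\|\le\chi$.*

Case 1 includes Gaussian perturbations, and random bit flips of a subGaussian vector on the cube. Case 2(c) includes every zero-field lattice ferromagnet with bounded susceptibility.

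The second result combines case 2(a) with Theorem 4.1.

**Theorem 2.2.** *Consider covariates drawn from Ising models of width at most $\lambda$. If $\lambda<1$, then (1.1) is attainable in polynomial time. If $\lambda>1$ and the sparse noisy parity assumption holds, then (1.1) is not attainable in polynomial time for any constant $C$, even when $o=0$ and the model is known.*

### 2.2 Relationship to previous studies

#### 2.2.1 Case where the covariates have a density

Constant factors were obtained for homogeneous halfspaces under isotropic log-concave distributions in [2], and for general halfspaces under the Gaussian distribution with strong contamination in [11]. General halfspaces under log-concave distributions are treated in [10, 31].

For homogeneous halfspaces and label noise, [13] needs only tail bounds together with upper and lower bounds on two-dimensional densities. That result covers Gaussian perturbations when the boundary passes through the mean and $o=0$. Theorem 2.1 allows any threshold, covariate outliers and discrete perturbations.

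#### 2.2.2 Case where the covariates are discrete

For the uniform distribution on the cube, [5] gave the first fully polynomial algorithm, with error $O(\mathrm{opt}^{1/25})+\varepsilon$, and extended it to contamination. The later work [32] addresses error $\tilde O(\mathrm{opt})+\varepsilon$ for the same distribution. The cube is one instance of Assumption 2.1, but our concern is with dependent coordinates. There the tools of [5] (the critical index, coordinate influences and the Berry–Esseen theorem) do not directly apply.

The low-degree method [19] has been extended to high-temperature Ising models [6], to perturbed distributions [20] and to contamination [21]. It reaches $\mathrm{opt}+\varepsilon$ under label noise, but the exponent of $d$ in its running time grows with $1/\varepsilon$.

#### 2.2.3 Remaining problems

Our classifier is not itself a halfspace. The factor $C$ and the exponent of $1/\varepsilon$ in the running time depend on $\kappa$, and we have not optimized the sample size. We also leave open the critical width $\lambda=1$.

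## 3 Method and result

From now on, $C$ and $c$ denote positive constants that may change between occurrences. They are numerical unless stated otherwise. Constants $C_\kappa$ depend only on $\kappa$.

### 3.1 Some known results

**(F1) Generic chaining** (Talagrand; see [30, Sections 8.5–8.6]). Let $x$ be centered and $1$-subGaussian, let $g$ be standard Gaussian, and let $T\subset\mathbb R^d$ be bounded. With probability at least $1-2e^{-u^2}$,
$$\sup_{t\in T}|\langle t,x\rangle|\le C\Big(\mathbb E\sup_{t\in T}\langle t,g\rangle+u\sup_{t\in T}\|t\|\Big).$$

**(F2) Relative VC bounds** [29]. Consider a class of sets of VC dimension at most $D$, and the empirical measure $\mathbb P_n$ of $n\ge D$ i.i.d. points. Put $r=C(D\log(en/D)+\log(2/\delta))/n$. With probability at least $1-\delta$, every set $S$ in the class satisfies $\mathbb P_n(S)\le2\mathbb P(S)+r$ and $\mathbb P(S)\le2\mathbb P_n(S)+r$.

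**(F3) Robust mean estimation** [12]. There are a numerical $c_0>0$ and a polynomial-time estimator $\hat\mu$ with the following property. If $o/n\le c_0$ and $n\ge C(d\log(2d)+\log(1/\delta))$, then $\|\hat\mu-\mathbb Ex\|\le C\|\mathrm{Cov}(x)\|^{1/2}$ with probability at least $1-\delta$.

**(F4) Small balls** [27, Corollary 2.4]. Let $\xi$ have independent centered coordinates of variance one and $\psi_2$-norm at most $K$. For every nonzero matrix $\Gamma$ and every $z$,
$$\mathbb P\big(\|\Gamma\xi-z\|<\|\Gamma\|_{\rm F}/2\big)\le2\exp\big(-c\|\Gamma\|_{\rm F}^2/(K^4\|\Gamma\|^2)\big).$$

### 3.2 Method

Let $c_1\ge2$ be the numerical constant of Proposition 5.1, and let $c_2=2c_1^{1/4}$. The tuning parameters are
$$R=\frac2\kappa,\quad \nu=\frac{\kappa^2}{512},\quad \rho=\frac{\kappa^4}{16c_2^3},\quad \tau=\frac{\nu\rho^2}{100c_2^2},\quad A=1+\frac{12c_2^2}{\tau^2},\quad \alpha=\frac{\tau^2}{64A},\quad\gamma=4\alpha,$$
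$$k=\Big\lceil\log\frac8{\alpha\varepsilon}\Big\rceil,\qquad m=\Big\lceil\frac2\kappa\log\frac{64}\varepsilon\Big\rceil .$$
Only $k$ and $m$ depend on $\varepsilon$. The outer loop is smooth boosting, in the entropic form of [4]. Smooth boosting was combined with outlier removal in [22].

> **Algorithm 1: ROBUST-HALFSPACE**
>
> 1. Compute $\hat\mu$ by (F3), and replace each $X_i$ by $(X_i-\hat\mu)/L$.
> 2. For each $\eta\in\{\varepsilon,2\varepsilon,4\varepsilon,\dots\}\cap(0,1]$, put $T=\lfloor2\gamma^{-2}\log(1/\eta)\rfloor+1$. For $t=0,\dots,T-1$:
>    - Let $p^t$ maximize, over probability vectors with $\|p\|_\infty\le1/(\eta n)$, the function
>    $$\Phi_t(p)=-\gamma\sum_ip_iY_i\sum_{j\le t}f_j(X_i)-\sum_ip_i\log(np_i).$$
>    - Set $(w,F)\leftarrow\text{WEIGHT}(p^t)$.
>    - Set $f_{t+1}\leftarrow\text{WEIGHTED-HUBER-SEARCH}(p^t,w,F)$.
>
>    If a call fails, abandon this $\eta$. Otherwise record $\mathrm{sgn}(f_1+\dots+f_T)$.
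> 3. Among the recorded classifiers and the constant $+1$, return one with the fewest observed mistakes, expressed in the original coordinates.

Below, $X_i$ denotes the normalized covariate.

#### 3.2.1 WEIGHT

Let $\mathfrak M$ be the set of fully symmetric 4-tensors $M$ that, viewed as $d^2\times d^2$ matrices, satisfy $M\succeq0$ and $\mathrm{Tr}(M)\le1$. It contains $v^{\otimes4}$ for every unit vector $v$.

Put $q_M(a)=\langle M,a^{\otimes4}\rangle$. Then $0\le q_M(a)\le\|a\|^4$. The function $q_M$ is convex, because its second derivative in direction $u$ is $12(a\otimes u)^\top M(a\otimes u)\ge0$. Define
$$G_M(x)=\min_{a\in\mathbb R^d}\Big\{q_M(a)+\frac{\|x-a\|^2}k\Big\},\qquad \Delta(p)=\Big\{w:\ \sum_iw_i=1,\ 0\le w_i\le\frac{p_i}{1-2\alpha}\Big\}.$$

> **Algorithm 2: WEIGHT**
>
> 1. Find $w$ and $a_1,\dots,a_n$ that solve, to additive accuracy $1$,
> $$\min_{w\in\Delta(p)}\ \min_{a_1,\dots,a_n}\ \max_{M\in\mathfrak M}\ \sum_iw_i\Big(q_M(a_i)+\frac{\|X_i-a_i\|^2}k\Big).\tag{3.1}$$
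> Fail if the attained value exceeds $c_1$. Put $b_i=X_i-a_i$.
> 2. Let $F_1$ be spanned by the eigenvectors of $\sum_iw_ib_ib_i^\top$ with eigenvalue above $\alpha$.
> 3. Let $F_2$ be spanned by the eigenvectors of the $w$-weighted covariance of the $X_i$ with eigenvalue below $\kappa^2/2$. Fail if $\dim F_2\ge m$.
> 4. Return $w$ and $F=F_1+F_2$.

For fixed $w$, the problem in $(a_i)$ is convex, and its objective is evaluated by a semidefinite program. By Sion's minimax theorem its value is $\max_M\sum_iw_iG_M(X_i)$, which is convex in $w$. Hence the ellipsoid method solves (3.1) in polynomial time.

We write $w(S)=\sum_{i\in S}w_i$. The symbols $\mathbb E_w$, $\|\cdot\|_{w,1}$ and $\|\cdot\|_{w,2}$ denote the mean and the $L_1$ and $L_2$ norms under $w$.

#### 3.2.2 COVER

Let $H$ be the Huber loss, equal to $t^2/2$ for $|t|\le1$ and to $|t|-1/2$ otherwise. The rescaled score $h_A(t)=AH'(t/A)$ clips $t$ to $[-A,A]$.

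The standard size bound for solutions of linear inequalities gives a computable number $B\ge1$, with $\log B$ polynomial in the input length, that has the following property. If a halfspace classifies a subset of the data correctly, then some affine $\ell$ with coefficient norm at most $B$ satisfies $Y_i\ell(X_i)\ge1$ on that subset.

> **Algorithm 3: COVER** (input: $w$ and a subspace $V$)
>
> 1. Draw $\lceil C\alpha^{-1}\log(1/\alpha)(\dim V+1)\rceil$ indices independently from $w$.
> 2. Cover $\mathbb R$ by $(-\infty,-A]$, $[A,\infty)$, and $\lceil2A/\alpha\rceil$ closed intervals of length at most $\alpha$.
> 3. For each assignment of intervals to the drawn indices, use linear programming to seek an affine $\ell$ with $\nabla\ell\in V$, coefficients in $[-B,B]$, and each $\ell(X_i)$ in its assigned interval.
> 4. Repeat steps 1–3 independently $\lceil\log_2(N_{\rm call}/\delta)\rceil$ times, and return all functions found.

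Here $N_{\rm call}$ is the a priori bound on the total number of calls to COVER that follows from Proposition 5.4.

#### 3.2.3 WEIGHTED-HUBER-SEARCH

Call an affine function $\ell$ *thin* if $w\{i:|\ell(X_i)|>1\}\le\nu$. *Rounding* an affine function means rounding its coefficients to a fixed dyadic grid. The grid is fine enough that the gradient and all the values $\ell(X_i)$ change by at most $1/4$.

> **Algorithm 4: WEIGHTED-HUBER-SEARCH** (start with $W=\emptyset$)
>
> 1. Put $V=F+\mathrm{span}\{\nabla\ell:\ell\in W\}$ and $\mathcal L=\text{COVER}(w,V)$.
> 2. For each $\ell\in\mathcal L$, compute to additive accuracy $\tau/2$
> $$\hat v\in\operatorname*{argmin}_{v\perp V}\ \sum_iw_i\,\tau H\Big(\frac{h_A(\ell(X_i))+\langle v,X_i\rangle}\tau\Big).\tag{3.2}$$
> Let $\ell'$ be the rounding of $10R(\ell+\langle\hat v,\cdot\rangle)$. Say that $\ell'$ *passes* if it is thin and $1/2\le\|\hat v\|\le3/2$.
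> 3. If some $\ell'$ passes, add one such function to $W$. Then, while some gradient in $W$ is at distance less than $R$ from the span of the others, delete its function. Fail if $|W|\ge4m$, and otherwise return to step 1.
> 4. If none passes, let $\bar v$ maximize $\mathbb E_w[Y\langle v,X\rangle]$ over $v\perp V$ with $\|v\|\le1$. Among the halfspaces $f=\mathrm{sgn}(\ell-t)$ with $\ell\in\mathcal L\cup\{\langle\bar v,\cdot\rangle\}$ and $t\in\mathbb R$, return one that maximizes $\sum_ip_iY_if(X_i)$.

#### 3.2.4 An intuitive meaning of the algorithms

Boosting may place all its weight on an $\varepsilon$-fraction of the sample. That fraction can have heavy tails even when it contains no outlier, so no filter can make all its directions well behaved. Problem (3.1) asks for less. It splits the data into a part with certified fourth moments and a remainder of total energy $O(\log(1/\varepsilon))$. The remainder matters only in $O(\log(1/\varepsilon))$ dimensions, where exhaustive search takes polynomial time.

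One difficulty remains. The optimal affine function may be very small on most of the weighted sample, compared with the part of its gradient outside $V$. In that case the data satisfy an approximate linear relation, and Huber regression finds it. The small-ball condition allows only $O(\log(1/\varepsilon))$ well-separated relations, so $V$ stays small.

### 3.3 Result

**Theorem 3.1.** *Suppose that Assumption 2.1 holds and that*
$$n\ge C_\kappa\,\varepsilon^{-2}\big(d^4\log(d/\varepsilon)+\log(1/\delta)\big).$$
*Algorithm 1 runs in time $\varepsilon^{-C_\kappa}$ times a polynomial in the input length and $\log(1/\delta)$. With probability at least $1-5\delta$, its output satisfies*
$$\mathrm{err}(\hat f)\le\frac C\alpha\Big(\mathrm{opt}+\frac on+\varepsilon\Big).$$

Rescaling $\varepsilon$ gives Theorem 2.1.

**Remark 3.1.** Running time refers to rational inputs. Gaussian-perturbed covariates can first be rounded to polynomially many digits, which changes $L$ and $\kappa$ by constant factors and $\mathrm{opt}$ by at most $\varepsilon$. We treat the eigenvectors and the vectors $p^t$ as exact, since computing them to polynomially many digits affects only numerical constants. The rounding in Algorithm 4 prevents bit lengths from growing between rounds.

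## 4 Ising models above the threshold

A *$K$-clause* consists of distinct indices $j_1,\dots,j_K\in\{1,\dots,N\}$ and signs $s_1,\dots,s_K$. Given a secret $z\in\{\pm1\}^N$, its noisy label is $\prod_ls_lz_{j_l}$, flipped independently with probability $\varrho$.

**Assumption 4.1** (sparse noisy parity; cf. [1, 8]). For every $\varrho\in(0,1/2)$ and all large constants $K$, the following holds. Given $N^{K/4}$ independent uniform clauses, no $\mathrm{poly}(N)$-time algorithm distinguishes, with constant advantage, the noisy labels of a uniform secret from independent uniform labels.

Known polynomial-time attacks need about $N^{K/2}$ clauses.

**Theorem 4.1.** *Suppose that Assumption 4.1 holds, and fix $\lambda>1$ and $C_*\ge1$. No $\mathrm{poly}(d)$-time learner outputs, with probability $2/3$, a polynomial-time classifier of error at most $C_*\mathrm{opt}+1/10$ whenever $x$ follows an Ising model of width at most $\lambda$. This holds even if $o=0$ and the learner is given $(J,\theta)$.*

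## 5 Key techniques

In Sections 5 and 6, we assume the hypotheses of Theorem 3.1 and $o/n\le c_0$. The first proposition contains the probabilistic input.

**Proposition 5.1.** *There is a numerical constant $c_1\ge2$ such that, with probability at least $1-3\delta$, both of the following hold.*

1. *For every $M\in\mathfrak M$, at most $\alpha\varepsilon n$ indices $i\in\mathcal I$ satisfy $G_M(X_i)>c_1-1$.*
2. *For every $U\in\mathbb R^{m\times d}$ with orthonormal rows and every $z$, at most $\varepsilon^2n/1024$ indices $i\in\mathcal I$ satisfy $\|UX_i-z\|\le\kappa\sqrt m$.*

Part 1 plays the role of Proposition 5.1 of [28]. Applying Talagrand's comparison theorem to norms defined by moment relaxations is an idea of Diakonikolas, Hopkins, Pensia and Tiegel [9]. The additional Euclidean term in $G_M$ keeps the bound constant at failure probability $e^{-k}$.

From here on, we work on the event of Proposition 5.1. Fix a halfspace $f^*$ with $\mathrm{err}(f^*)\le\mathrm{opt}+\varepsilon$, and put
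$$\mathcal B=\mathcal O\cup\{i:f^*(x_i)\ne y_i\}.$$
Call a probability vector $p$ *admissible* if $\|p\|_\infty\le1/(\varepsilon n)$ and $p(\mathcal B)\le\alpha$.

**Proposition 5.2.** *Whenever WEIGHT does not fail, we have $w\le2p$, $\|w-p\|_1\le4\alpha$, $\dim F\le c_1k/\alpha+m$, and*
$$\rho\|v\|\le\|\langle v,X\rangle\|_{w,1}\le\|\langle v,X\rangle\|_{w,2}\le c_2\|v\|\qquad\text{for all }v\perp F.\tag{5.1}$$
*It does not fail if $p$ is admissible.*

**Proposition 5.3.** *If $p$ is admissible, there do not exist $4m$ thin functions such that each gradient is at distance at least $R$ from the span of the other gradients.*

**Lemma 5.1.** *With probability at least $1-\delta/N_{\rm call}$, the output $\mathcal L$ of COVER has the following property. For every affine $u$ with $\nabla u\in V$ and coefficients in $[-B,B]$, some $\ell\in\mathcal L$ satisfies*
$$w\{i:|h_A(\ell(X_i))-h_A(u(X_i))|>\alpha\}\le\alpha.\tag{5.2}$$

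**Proposition 5.4.** *Algorithm 4 always stops within $Cm\log(2dB)$ rounds. If $p$ is admissible and every call to COVER has the property in Lemma 5.1, then it returns a halfspace $f$ with $\sum_ip_iY_if(X_i)\ge\gamma$.*

## 6 Proofs of the propositions in Section 5

### 6.1 Proof of Proposition 5.1

Put $x^\circ=(x-\mathbb Ex)/L$. By (F3), with probability at least $1-\delta$ we have $X_i=x_i^\circ+\mu_0$ for all $i\in\mathcal I$, where $\|\mu_0\|\le C$.

Fix $M\in\mathfrak M$. Since $q_M$ is nonnegative, even, convex and homogeneous of degree four, $q_M^{1/4}$ is a seminorm. Therefore so is
$$N_M(x)=\min_a\big\{q_M(a)^{1/4}+k^{-1/2}\|x-a\|\big\}.$$
Write $N_M(x)=\sup_{t\in T}\langle t,x\rangle$, where $T=\{t:\langle t,\cdot\rangle\le N_M\}$.

Taking $a=0$ shows that $\sup_T\|t\|\le k^{-1/2}$. Taking $a=x$ and using Isserlis' formula gives
$$\mathbb E\sup_{t\in T}\langle t,g\rangle\le(\mathbb Eq_M(g))^{1/4}=(3\,\mathrm{Tr}M)^{1/4}\le3^{1/4}.$$
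Apply (F1) with $u=\sqrt k$, once to $T$ and once to the unit ball. With probability at least $1-4e^{-k}\ge1-\alpha\varepsilon/2$,
$$N_M(x^\circ)\le C\qquad\text{and}\qquad\|x^\circ\|\le C\sqrt{d+k}.\tag{6.1}$$
By Chernoff's bound, the probability that (6.1) fails for more than $\alpha\varepsilon n$ of the $n$ clean points is at most $e^{-\alpha\varepsilon n/6}$.

The set $\mathfrak M$ lies in the Frobenius unit ball. It therefore has a $(d+k)^{-2}$-net of size at most $(3(d+k)^2)^{d^4}$. By the assumption on $n$, with probability at least $1-\delta$ the preceding count is at most $\alpha\varepsilon n$ for every element of the net.

Let $M'\in\mathfrak M$ be arbitrary, and let $M$ be a nearest net element. The minimizer $a$ in $N_M(x)$ satisfies $\|a\|\le2\|x\|$, by comparison with $a=0$. Hence
$$N_{M'}(x)\le N_M(x)+2\|M-M'\|_{\rm F}^{1/4}\|x\|.$$
Also $N_{M'}(\mu_0)\le\|\mu_0\|$. Thus $N_{M'}(X_i)\le C$ for every $i\in\mathcal I$ that satisfies (6.1) for $M$. Since $G_{M'}\le N_{M'}^4+N_{M'}^2$, part 1 follows.

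For part 2 we may assume $m\le d$. In the original coordinates, each set in question has probability at most $e^{-\kappa m}\le\varepsilon^2/4096$. The sets are defined by quadratic inequalities, so their VC dimension is at most $(d+1)^2$. Now apply (F2), with $r\le\varepsilon^2/2048$. ∎

### 6.2 Proof of Proposition 5.2

Suppose first that WEIGHT does not fail. From $(1-2\alpha)w\le p$ we obtain $w\le2p$ and $\|w-p\|_1=2\sum_i(w_i-p_i)_+\le4\alpha$.

The attained value is at most $c_1$. So, for all unit vectors $v$,
$$\mathbb E_w\langle v,a\rangle^4\le c_1,\qquad\mathbb E_w\|b\|^2\le c_1k.$$
The second inequality gives $\dim F_1\le c_1k/\alpha$.

Let $v\perp F$ be a unit vector, and put $Z=\langle v,X\rangle$. For every index set $S$, the Cauchy–Schwarz inequality and $v\perp F_1$ give
$$\|1_SZ\|_{w,2}\le(c_1w(S))^{1/4}+\sqrt\alpha.\tag{6.2}$$
In particular, $\|Z\|_{w,2}\le c_2$.

Take $t=4c_2^3/\kappa^2$ and $S=\{|Z|>t\}$. Then $w(S)\le c_2^2/t^2$, so the right side of (6.2) is at most $\kappa/4+\sqrt\alpha\le\kappa/2$. Since $v\perp F_2$,
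$$\kappa^2/2\le\|Z\|_{w,2}^2\le t\|Z\|_{w,1}+\kappa^2/4.$$
Thus $\|Z\|_{w,1}\ge\kappa^2/(4t)=\rho$, which proves (5.1).

Now let $p$ be admissible. The function $G_M$ is concave in $M$. By the minimax theorem, the value of (3.1) therefore equals
$$\max_{M\in\mathfrak M}\ \min_{w\in\Delta(p)}\ \sum_iw_iG_M(X_i).$$
For each $M$, the set $\{i\in\mathcal I:G_M(X_i)\le c_1-1\}$ has $p$-mass at least $1-2\alpha$. The vector $p$ conditioned on this set belongs to $\Delta(p)$. So the value is at most $c_1-1$, and step 1 succeeds.

Since $w\le2p$, admissibility and part 2 of Proposition 5.1 give, for all $U$ and $z$,
$$w(\mathcal B)\le2\alpha,\qquad w\{i\in\mathcal I:\|UX_i-z\|\le\kappa\sqrt m\}\le\varepsilon/512.\tag{6.3}$$
Suppose that $\dim F_2\ge m$. Take the rows of $U$ in $F_2$, and put $z=\mathbb E_wUX$. Markov's inequality gives $w\{\|UX-z\|\le\kappa\sqrt m\}\ge1/2$, which contradicts (6.3). ∎

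### 6.3 Proof of Proposition 5.3

Suppose that $\ell_1,\dots,\ell_{4m}$ are such functions, and put $E_i=\{j:|\ell_j(X_i)|>1\}$. By Markov's inequality, the indices with $|E_i|\le8\nu m$ have $w$-mass at least $1/2$.

The binary entropy of $q$, in nats, is at most $2\sqrt q$. So the number of sets $E\subset\{1,\dots,4m\}$ with $|E|\le8\nu m$ is at most
$$\exp(8m\sqrt{2\nu})=e^{\kappa m/2}\le128/\varepsilon.$$

Fix such an $E$, and choose $2m$ functions with indices outside $E$. Write them jointly as $x\mapsto\Gamma x+\zeta$. Each diagonal entry of $(\Gamma\Gamma^\top)^{-1}$ is the inverse squared distance of a row from the span of the other rows. Hence the trace of this matrix is at most $2m/R^2$, and at least $m$ singular values of $\Gamma$ are at least $R/\sqrt2$.

Let the rows of $U$ be $m$ corresponding right singular vectors. If $E_i=E$, then $\|\Gamma X_i+\zeta\|\le\sqrt{2m}$. Projecting onto the matching left singular vectors gives
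$$\|UX_i-z\|\le2\sqrt m/R=\kappa\sqrt m,$$
for a point $z$ that depends only on $E$.

By (6.3), the indices with $|E_i|\le8\nu m$ thus have mass at most $2\alpha+(128/\varepsilon)(\varepsilon/512)<1/2$. This is a contradiction. ∎

### 6.4 Proof of Lemma 5.1

The inequality $h_A(\ell)-h_A(u)>\alpha$ holds exactly when $\ell-u>\alpha$, $\ell>\alpha-A$ and $u<A-\alpha$. So the set in (5.2) is a union of two intersections of three halfspaces with normals in $V$. Such sets have VC dimension at most $C(\dim V+1)$.

By (F2), in each repetition, with probability at least $1/2$, every such set that misses the drawn indices has $w$-mass at most $\alpha$. Suppose that this happens, and consider an assignment of intervals containing the values of $u$. Its linear program is feasible, and any solution $\ell$ satisfies $|h_A(\ell)-h_A(u)|\le\alpha$ at the drawn indices. This gives (5.2). All repetitions fail with probability at most $\delta/N_{\rm call}$. ∎

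### 6.5 Proof of Proposition 5.4

**Termination.** We use a volume potential, as in the construction of barycentric spanners [33]. Let $\Psi(W)$ be the volume of the parallelepiped spanned by the gradients in $W$, divided by $(2R)^{|W|}$. Initially $\Psi=1$.

An added gradient is at distance at least $5R-1/4\ge4R$ from $V$. So the gradients stay linearly independent, and each addition at least doubles $\Psi$. A deletion divides the volume by a number smaller than $R$, so it too at least doubles $\Psi$.

At all times $|W|\le4m$, and every gradient has norm at most $10R(\sqrt dB+2)$. Thus $\Psi\le(5\sqrt dB+10)^{4m}$, which bounds the number of rounds. If $p$ is admissible, Proposition 5.3 excludes failure in step 3.

**The last round.** Choose an affine $\ell^*$ with coefficient norm at most $B$ and $Y_i\ell^*(X_i)\ge1$ for all $i\notin\mathcal B$. With $V$ as in the last round, write
$$\ell^\circ=\frac{\ell^*}{\max\{1,\mathrm{dist}(\nabla\ell^*,V)\}}=u+\langle v,\cdot\rangle,\qquad\nabla u\in V,\quad v\perp V,\quad\|v\|\le1.$$
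The coefficients of $u$ lie in $[-B,B]$, so some $\ell\in\mathcal L$ satisfies (5.2). We identify functions with their values on the data, and put $\phi=h_A(\ell)$ and $Z=\langle v,X\rangle$. By (5.1),
$$w\{|Z|>A-1\}\le\tau^4/(144c_2^2).\tag{6.4}$$

#### 6.5.1 Case I: $w\{|\ell^\circ|>\tau\}\le\tau$

We show that some $\ell'$ passes, so this case cannot occur in the last round. Here $\|v\|=1$, because otherwise $|\ell^\circ|\ge1$ outside $\mathcal B$.

Let $S$ be the union of $\{|\ell^\circ|>\tau\}$ and the sets in (5.2) and (6.4). Then $w(S)\le3\tau$. Outside $S$ we have $|u|\le A-1+\tau$, and hence $|\phi-u|\le\alpha$ and $|\phi|<A$. Therefore
$$\phi=\ell\quad\text{and}\quad|\phi+Z|\le2\tau\qquad\text{outside }S.\tag{6.5}$$

Let $\hat v$ be the solution of (3.2) for this $\ell$, and put $Z'=\langle\hat v-v,X\rangle$. Since $|t|-\tau/2\le\tau H(t/\tau)\le|t|$,
$$\|\phi+Z+Z'\|_{w,1}\le\|\phi+Z\|_{w,1}+\tau.$$
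The difference $|\phi+Z+Z'|-|\phi+Z|$ is at least $|Z'|-4\tau$ outside $S$, and at least $-|Z'|$ on $S$. Using both sides of (5.1), and $2c_2\sqrt{3\tau}\le\rho/2$, we obtain
$$\|Z'\|_{w,1}\le5\tau+2\|1_SZ'\|_{w,1}\le5\tau+2c_2\sqrt{3\tau}\,\|\hat v-v\|\le5\tau+\tfrac12\|Z'\|_{w,1}.$$
Thus $\|Z'\|_{w,1}\le10\tau$ and $\|\hat v-v\|\le10\tau/\rho\le1/2$. In particular, $1/2\le\|\hat v\|\le3/2$.

By (6.5), outside $S$ we have $|\ell'|\le1/4+20R\tau+10R|Z'|\le1/2+10R|Z'|$. Markov's inequality gives
$$w\{|\ell'|>1\}\le3\tau+200R\tau\le\nu.$$
So $\ell'$ passes.

#### 6.5.2 Case II: $w\{|\ell^\circ|>\tau\}>\tau$

Let $S_0=\mathcal B\cup\{|Z|>A-1\}$. By (6.3) and (6.4), $w(S_0)\le\tau^4/(64c_2^2)$. Put $\psi=h_A(u)+Z$, and consider three kinds of indices.

- Outside $S_0$, we have $Y\psi\ge\min\{|\ell^\circ|,1\}$. Indeed, $\psi=\ell^\circ$ if $|u|\le A$. If $|u|>A$, then $\psi$ and $\ell^\circ$ both have the sign of $u$, and $|\psi|\ge1$.
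- On $S_0\setminus\mathcal B$, the value $\psi$ is a convex combination of $\ell^\circ$ and $Z$. So $Y\psi\ge-|Z|$.
- On $\mathcal B$, we have $Y\psi\ge-A-|Z|$.

By (5.2), $\|\phi-h_A(u)\|_{w,1}\le3A\alpha$. Combining these bounds,
$$\mathbb E_w[Y(\phi+Z)]\ge\tau(\tau-w(S_0))-c_2\sqrt{w(S_0)}-5A\alpha\ge\tau^2\Big(\frac78-\frac18-\frac5{64}\Big)\ge\frac{\tau^2}2.$$

Hence either $\mathbb E_w[Y\phi]\ge\tau^2/4$ or $\mathbb E_w[Y\langle\bar v,X\rangle]\ge\tau^2/4$. In the latter case, clipping loses at most $c_2^2/A\le\tau^2/12$, because $|t-h_A(t)|\le t^2/A$. In both cases, some $\tilde\ell\in\mathcal L\cup\{\langle\bar v,\cdot\rangle\}$ satisfies
$$\mathbb E_w[Yh_A(\tilde\ell)]\ge\tau^2/8=8A\alpha.$$

Finally, $h_A(s)/A$ is the mean of $\mathrm{sgn}(s-t)$ for $t$ uniform on $[-A,A]$. So some halfspace $\mathrm{sgn}(\tilde\ell-t)$ has correlation at least $8\alpha$ with $Y$ under $w$. Since $\|w-p\|_1\le4\alpha$, its correlation under $p$ is at least $4\alpha=\gamma$. ∎

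## Appendix A Proof of Theorem 3.1

### A.1 Running time

Every subspace $V$ that occurs has dimension at most $c_1k/\alpha+5m\le C_\kappa\log(1/\varepsilon)$. Hence one repetition of COVER solves at most $\varepsilon^{-C_\kappa}$ linear programs.

Algorithm 4 is called at most $C_\kappa\log^2(1/\varepsilon)$ times. By Proposition 5.4, we may therefore take $N_{\rm call}=C_\kappa\log^3(1/\varepsilon)\log(2dB)$. Each remaining operation takes polynomial time.

### A.2 Error bound

The bound is trivial if $o/n>c_0$, so assume otherwise. Majority votes of at most $T$ halfspaces have VC dimension $O(dT\log(2T))$. Therefore, with probability at least $1-5\delta$, all of the following hold:

- the conclusions of Proposition 5.1;
- the conclusion of Lemma 5.1, for every call;
- (F2) with $r\le\varepsilon$ on the clean sample, for the error sets of $f^*$ and of all possible outputs.

In particular, $|\mathcal B|/n\le o/n+2\,\mathrm{opt}+3\varepsilon$.

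Let $\eta$ be the smallest number $2^j\varepsilon$, $j\ge0$, with $\eta\ge|\mathcal B|/(\alpha n)$. If $\eta>1$, the bound is again trivial. Otherwise, every $p^t$ in the run for this $\eta$ is admissible. By Propositions 5.2 and 5.4, no call fails and $\sum_ip_i^tY_if_{t+1}(X_i)\ge\gamma$.

Optimality of $p^t$ and Pinsker's inequality give, for every feasible $p$,
$$\Phi_t(p)\le\Phi_t(p^t)-\mathrm{KL}(p\,\|\,p^t)\le\Phi_t(p^t)-\tfrac12\|p-p^t\|_1^2.$$
It follows that
$$\Phi_{t+1}(p)\le\Phi_t(p^t)-\tfrac12\|p-p^t\|_1^2-\gamma\big(\gamma-\|p-p^t\|_1\big)\le\Phi_t(p^t)-\gamma^2/2.$$
Since $\max\Phi_0=0$, we obtain $\max\Phi_T<-\log(1/\eta)$.

Suppose that the majority vote made at least $\eta n$ observed mistakes. The uniform vector on those indices would be feasible and would have $\Phi_T\ge-\log(1/\eta)$, a contradiction.

So $\hat f$ makes fewer than $\eta n$ mistakes on the observed sample, and fewer than $\eta n+o$ on the clean sample. Hence $\mathrm{err}(\hat f)\le2(\eta+o/n)+\varepsilon$. The theorem follows from $\eta\le\varepsilon+2|\mathcal B|/(\alpha n)$. ∎

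## Appendix B Proof of Theorem 4.1

The interpolation of parity below is due to Daniely [8]. The use of Curie–Weiss blocks as gadgets follows [17, 26]. Fix $\lambda'\in(1,\lambda)$, $\varrho=1/(200C_*)$ and a large $K$, and let $N\to\infty$. Constants may depend on these fixed quantities.

### B.1 Encoding a clause

Put $r=\lceil\sqrt{2K\log(2/\varrho)}\rceil$. For a clause, let $e_{l,j,s}\in\{0,1\}$ indicate that $(j_l,s_l)=(j,s)$. Encode the clause by all products of between $1$ and $r$ distinct indicators. The number $D$ of these bits satisfies $N\le D\le(2KN+1)^r$.

Let $E$ be the sum of the following penalties:

- $(\sum_{j,s}e_{l,j,s}-1)^2$, for each $l$;
- $e_{l,j,s}e_{l',j,s'}$, for each $l\ne l'$ and all $j,s,s'$;
- $ab-2(a+b)q+3q$, for each bit $q$ of degree at least two, written in one fixed way as a product $ab$ of bits of lower degree.

The last expression is nonnegative on bits, and vanishes exactly when $q=ab$. Rewrite the bits as $\sigma\in\{\pm1\}^D$, and reduce $E$ to multilinear form. Then $E$ is quadratic, it vanishes on encodings of clauses, and it is at least $1$ at all other $\sigma$.

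For a fixed secret, $S=\sum_ls_lz_{j_l}$ is linear in the indicators and determines the noiseless label. It is a sum of $K$ independent signs, so $\mathbb P(|S|>r)\le\varrho$. It takes at most $r+1$ values in $[-r,r]$. Interpolating the noiseless label on these values gives a polynomial of degree at most $r$ in $S$, and hence an affine function $\ell(\sigma)$. This function equals the observed label with probability at least $1-2\varrho$.

### B.2 The Ising model

Let $u_*>0$ solve $u_*=\tanh(\lambda'u_*)$. Put $\tilde E(u)=2D\,E(u/u_*)$ and $\tilde\ell(u)=\ell(u/u_*)$. For large $N$, the absolute values of the coefficients of each of these polynomials sum to at most $D^4$.

Take an odd $t\in[D^{24},2D^{24}]$, and split $d=Dt$ spins into $D$ blocks of size $t$. Let $\bar x\in[-1,1]^D$ be the vector of block means, and let $\sigma(x)$ be its sign vector. Define
$$Q(x)\propto\exp\big(\lambda't\|\bar x\|^2/2\big),\qquad P(x)\propto Q(x)\,e^{-\tilde E(\bar x)}.$$
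Then $P$ is an Ising model with width at most $\lambda'+O(D^4/t)\le\lambda$ and external field $O(D^4/t)$. It does not depend on the secret.

Under $Q$, the blocks are independent Curie–Weiss models and $\sigma(x)$ is uniform. The rate function of a block mean has its only minima at $\pm u_*$, and they are nondegenerate [16]. By Stirling's formula, the set
$$\mathcal T=\{x:\|\bar x-u_*\sigma(x)\|_\infty\le t^{-1/3}\}$$
therefore satisfies $Q(\mathcal T^c\mid\sigma)\le e^{-cD^8}$. On $\mathcal T$,
$$|\tilde E(\bar x)-2D\,E(\sigma(x))|<1,\qquad|\tilde\ell(\bar x)-\ell(\sigma(x))|<1.\tag{B.1}$$

Let $\mathcal T_0=\mathcal T\cap\{E(\sigma(x))=0\}$. The mass of $Qe^{-\tilde E}$ is at least $2^{-D-1}e^{-1}$ on $\mathcal T_0$. It is at most $e^{1-2D}$ on $\mathcal T\setminus\mathcal T_0$, and at most $e^{D^4-cD^8}$ on $\mathcal T^c$. Hence $P$ is within total variation distance $e^{-cD}$ of $P(\cdot\mid\mathcal T_0)$.

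### B.3 The reduction

Given a labeled clause, draw $x$ from $Q$ conditioned on $\sigma(x)$ being its encoding. To do so, draw each block sum from its explicit distribution, and arrange the spins of the block uniformly. Keep $x$, with the label of the clause, with probability $1_{\mathcal T}(x)e^{-1-\tilde E(\bar x)}$. These steps take polynomial time, up to exponentially small error.

By (B.1), each labeled clause is kept with probability at least $1/8$. A kept $x$ has law $P(\cdot\mid\mathcal T_0)$. Thus polynomially many kept examples are within total variation distance $o(1)$ of i.i.d. examples with marginal $P$.

If the labels come from a secret, (B.1) shows that the halfspace $\mathrm{sgn}(\tilde\ell(\bar x))$ has error at most $16\varrho+o(1)$. The assumed learner then reaches error at most $1/5$ with probability at least $2/3-o(1)$. If the labels are uniform, every classifier has error $1/2$. Testing on $N$ fresh kept examples distinguishes the two cases.

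Suppose that the learner runs in time $d^{a}$. Since $d\le2D^{25}$, the reduction uses $N^{Car}$ clauses for a numerical $C$. As $r=O(\sqrt K)$, this is at most $N^{K/4}$ for large $K$, which contradicts Assumption 4.1. ∎

## Appendix C Proof of Proposition 2.1

In this appendix, constants depend on the parameters in the proposition. For the small-ball condition, it suffices to prove
$$\mathbb P(\|Ux-z'\|\le c\sqrt j)\le3e^{-cj}\tag{C.1}$$
for all $j$, $U$ and $z'$. We then take $\kappa$ small and use $j\ge1/\kappa$.

**Case 1.** Given $z$, the vector $e$ is centered and $CL_0$-subGaussian. So $x$ is $CL_0$-subGaussian. Inequality (C.1) follows from (F4), applied conditionally on $z$.

**Case 2, subGaussianity.**

- Under (a), the bound $\mathbb P(|\langle v,x-\mathbb Ex\rangle|>t)\le2e^{-ct^2/\|v\|^2}$ is proved in [18]; see also [14, Section 2].
- Under (b), the Poincaré inequality of [15] gives $\mathrm{Cov}(x)\preceq(1-s)^{-1}I$ for every external field. These covariances are the Hessians of $v\mapsto\log\mathbb Ee^{\langle v,x\rangle}$. So Taylor's formula gives a subGaussian bound.
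- Under (c), all mixed moments are nonnegative by Griffiths' inequality [24]. Hence $\mathbb Ee^{\langle v,x\rangle}\le\mathbb Ee^{\langle|v|,x\rangle}$, where $|v|$ is taken entrywise. Newman's inequality [23] bounds the latter by $\exp(\mathrm{Var}\langle|v|,x\rangle/2)\le e^{\chi\|v\|^2/2}$.

**Case 2, small balls.** We may assume $\lambda>0$, and we use the Hubbard–Stratonovich transformation. Put $\tilde J=J+\lambda I$, so that $0\preceq\tilde J\preceq2\lambda I$. Let $\zeta=\tilde J^{1/2}x+g$, with $g$ an independent standard Gaussian vector. Given $\zeta$, the spins are independent, with external field
$$\theta'=\theta+\tilde J^{1/2}\zeta=\theta+\tilde Jx+\tilde J^{1/2}g.$$

Let $\pi_i\le1$ be the squared norm of the $i$-th column of $U$, so that $\sum_i\pi_i=j$. The function $g\mapsto(\sum_i\pi_i(\tilde J^{1/2}g)_i^2)^{1/2}$ is $\sqrt{2\lambda}$-Lipschitz, and its mean is at most $\sqrt{\lambda j}$. By Gaussian concentration, it is at most $2\sqrt{\lambda j}$ with probability at least $1-e^{-j/4}$.

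On this event, Markov's inequality shows that the set
$$S=\{i:|\theta'_i|\le1+2\lambda+\sqrt{8\lambda}\}$$
satisfies $\sum_{i\in S}\pi_i\ge j/2$.

The set $S$ is determined by $\zeta$. Condition on a value of $\zeta$ with $\sum_{i\in S}\pi_i\ge j/2$, and on the spins outside $S$. The spins in $S$ are then independent, with variances bounded below. Apply (F4) to the columns of $U$ in $S$, scaled by the conditional standard deviations. This matrix has $\|\Gamma\|_{\rm F}^2\ge cj$ and $\|\Gamma\|\le1$, so (C.1) follows. ∎
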